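# The Hochschild homology of categorified quantum groups in every symmetrizable type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Živković proved that the trace of categorified quantum $\mathfrak{sl}_3$ over $\mathbb Z$ is Lusztig's integral form of the quantum group. We prove this for every symmetrizable Kac–Moody algebra, every commutative ground ring and every choice of parameters, and we show that all higher Hochschild homology vanishes. We also compute the algebraic $K$-theory. The main tool is a lift of Kashiwara's crystal lattice to the derived categories of KLR algebras.

## 1. Results

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with finite index set $I$, simple roots $\alpha_i$, coroots $h_i$ and symmetric form $\alpha_i\cdot\alpha_j=d_i\langle h_i,\alpha_j\rangle$, where $d_i\in\mathbb Z_{>0}$. Let $k$ be a nonzero commutative ring. For $i\ne j$ fix $Q_{ij}(x,y)=Q_{ji}(y,x)\in k[x,y]$, homogeneous of degree $-2\alpha_i\cdot\alpha_j$ when $\deg x=2d_i$ and $\deg y=2d_j$. Its leading coefficient, that of $x^{-\langle h_i,\alpha_j\rangle}$, must be a unit.

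These data define the KLR algebras $R_\beta$, their cyclotomic quotients $R^\Lambda_\beta$, and the categorified quantum group $\mathcal U$ [KL1, KL2, KL3, Ro, CL, Br1]. As in [Ž], the 1-morphisms of $\mathcal U$ carry grading shifts and its 2-morphisms preserve degree. We write $HH_n(\mathcal U)=\bigoplus_{\lambda,\mu}HH_n(\mathcal U(\lambda,\mu))$ for Hochschild–Mitchell homology over $k$. The trace is $\operatorname{Tr}=HH_0$. Put $\mathcal A=\mathbb Z[q,q^{-1}]$, and let $\mathbf f_{\mathcal A}$, $V_{\mathcal A}(\Lambda)$ and $\dot{\mathbf U}_{\mathcal A}$ be Lusztig's integral forms.

### Previous results

* Over $\mathbb Z$, the isomorphism $\operatorname{Tr}(\mathcal U)\cong\dot{\mathbf U}_{\mathcal A}$ is due to Beliakova–Habiro–Lauda–Živković for $\mathfrak{sl}_2$ [BHLŽ], and to Živković for $\mathfrak{sl}_3$ [Ž].
* Beliakova–Habiro–Lauda–Webster proved it over a field in type ADE [BHLW, Theorem 8.1].
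* Higher Hochschild homology vanishes for $\mathfrak{sl}_2$, and whenever there is a strongly upper-triangular basis of objects [BHLŽ], [BHLW, §8]. Such bases come from identifying indecomposable objects with the canonical basis. That identification fails in general, already for KLR algebras of type $A_5$ in characteristic 2 [Wi].
* In arbitrary type over a field, Hu–Shi [HS], extending [SVV], determined $HH_0(R_\beta^\Lambda)$ in internal degrees $\le0$. See [HMSW] for recent work on the centre.
* KLR algebras of finite type are affine cellular [KlL]. In arbitrary type, Murata [Mu] obtained affine highest weight structures on the subcategories attached to Weyl group elements.

### New results

There are no further assumptions on $\mathfrak g$, $k$ or $Q$.

**Theorem A.** *There is an isomorphism of $k[q,q^{-1}]$-algebras*
$$k\otimes_{\mathbb Z}\dot{\mathbf U}_{\mathcal A}\xrightarrow{\ \sim\ }\operatorname{Tr}(\mathcal U)$$
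*sending $E_i1_\lambda$ and $F_i1_\lambda$ to the classes of the identities of $\mathcal E_i\mathbf 1_\lambda$ and $\mathcal F_i\mathbf 1_\lambda$. Moreover, $HH_n(\mathcal U)=0$ for all $n>0$.*

The main theorem of [Ž] is the first assertion for $\mathfrak g=\mathfrak{sl}_3$, $k=\mathbb Z$ and $Q_{12}=x+y$.

A *finitary localizing invariant* is a functor $\mathbb E$ from small dg categories over $k$ to spectra which inverts Morita equivalences, takes Verdier quotient sequences to fibre sequences, and preserves filtered colimits. Examples are Hochschild homology, cyclic homology, nonconnective $K$-theory and $THH$ [Ke, §5], [BGT]. Write $\mathbb E_n=\pi_n\mathbb E$, and write $A\text{-gproj}$ for the category of finitely generated graded projective $A$-modules.

**Theorem B.** *For every finitary localizing invariant and every $n$,*
$$\begin{aligned}
\mathbb E_n(\mathcal U(\lambda,\mu))&\cong 1_\mu\dot{\mathbf U}_{\mathcal A}1_\lambda\otimes_{\mathbb Z}\mathbb E_n(k),\\
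\mathbb E_n(R_\beta\text{-gproj})&\cong(\mathbf f_{\mathcal A})_\beta\otimes_{\mathbb Z}\mathbb E_n(k),\\
\mathbb E_n(R^\Lambda_\beta\text{-gproj})&\cong V_{\mathcal A}(\Lambda)_{\Lambda-\beta}\otimes_{\mathbb Z}\mathbb E_n(k).
\end{aligned}$$

In particular, the categorification theorem $K_0(\operatorname{Kar}\mathcal U)\cong\dot{\mathbf U}_{\mathcal A}$ holds over $k=\mathbb Z$.

Let $\mathcal U^*$ be the variant of $\mathcal U$ with 2-morphisms of all degrees.

**Corollary C.** *The Hochschild homology of $\mathcal U^*$, of $R_\beta$ and of $R_\beta^\Lambda$ vanishes in negative internal degrees. In internal degree zero it is concentrated in $HH_0$, where it is the corresponding integral form at $q=1$, tensored with $k$.*

We do not compute the positive internal degrees.

Sections 3–5 lift Kashiwara's operators [Ka] to exact functors on derived categories. The induction plays the left operators against the right ones, as in the Kashiwara–Saito description of $B(\infty)$ [KS]. The string ordering of monomials goes back to Kashiwara and is used in [KL1]. A Gram–Schmidt procedure then produces exceptional collections. Section 6 passes to $\mathcal U$ through the triangular structure studied in [KL3, EL, Br2].

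## 2. Positive systems

All algebras are $\mathbb Z$-graded, are projective over $k$, and have a unit or enough idempotents. Let $D(A)$ be the unbounded derived category of graded left $A$-modules. Put $(qM)_d=M_{d-1}$ and $\operatorname{RHOM}(X,Y)=\bigoplus_d\operatorname{RHom}(q^dX,Y)$. Unless qualified, "degree" means internal degree. For a complex $C$ of graded $k$-modules, put
$$\operatorname{val}C=\inf\{d: C_d\text{ is not acyclic}\}.$$

For a set $\mathcal S$ of objects we use two localizing subcategories, both closed under all homological shifts:

* $\langle\mathcal S\rangle$ is generated by the $q^dS$ with $S\in\mathcal S$ and $d\ge0$;
* $\operatorname{Loc}(\mathcal S)$ is generated by the $q^dS$ with $S\in\mathcal S$ and $d\in\mathbb Z$.

We write $X\equiv Y\bmod\mathcal N$ if $X$ and $Y$ are joined by a zigzag of morphisms whose cones lie in the localizing subcategory $\mathcal N$. An object is *built from* a list of objects if it is a finite iterated extension of them.

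Suppose $\mathcal N$ is generated by compact objects. Then every $Z$ lies in a unique triangle $Z'\to Z\to Z''$ with $Z'\in\mathcal N$ and $Z''\in\mathcal N^\perp$. Both are exact functors of $Z$ and commute with sums [Ne]. We call $Z'$ the *$\mathcal N$-part* of $Z$, and $Z''$ its *projection* to $\mathcal N^\perp$.

**Definition.** Let $P_1,P_2,\dots$ be a finite or infinite sequence in $A\text{-gproj}$. Put $D_t=\operatorname{Loc}(P_1,\dots,P_t)$, let $\Delta_t$ be the projection of $P_t$ to $D_{t-1}^\perp$, and set
$$B_t=\operatorname{RHOM}(P_t,\Delta_t)=\operatorname{RHOM}(\Delta_t,\Delta_t).$$
The sequence is a *positive system* if $\operatorname{Loc}(P_1,P_2,\dots)=D(A)$ and, for all $t$, we have $\operatorname{val}B_t\ge0$ and $(B_t)_0\simeq k$, placed in homological degree zero.

**Proposition 2.1.** *For a positive system, the objects $q^dP_t$ induce an equivalence*
$$\bigoplus_t\bigoplus_{d\in\mathbb Z}\mathbb E(k)\xrightarrow{\ \sim\ }\mathbb E(A\text{-gproj}).$$

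*Proof.* Let $\mathcal T_t$ be the thick subcategory generated by the grading shifts of $P_1,\dots,P_t$. The union of the $\mathcal T_t$ is the category of perfect complexes, which is Morita equivalent to $A\text{-gproj}$.

By [Ne], $\mathcal T_t/\mathcal T_{t-1}$ embeds fully faithfully in $D_{t-1}^\perp$. It is generated by the objects $q^d\Delta_t$, and
$$\operatorname{RHom}(q^d\Delta_t,q^{d'}\Delta_t)=(B_t)_{d-d'}.$$
This is zero for $d<d'$ and is $k$ for $d=d'$. So these objects form an exceptional collection. Applying localization to its finite subcollections and passing to the colimit gives $\mathbb E(\mathcal T_t/\mathcal T_{t-1})\simeq\bigoplus_d\mathbb E(k)$. The five lemma now gives the assertion for each $\mathcal T_t$. Take the colimit over $t$. ∎

**Lemma 2.2.** *Positive systems are preserved by base change $k\to k'$. If $A$ has a positive system and $A'$ has a finite one, then $A\otimes A'$ has one. A polynomial algebra on generators of positive degree has a positive system with one member.*

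*Proof.* After base change, the projections are $k'\otimes^L_k\Delta_t$. For a tensor product, order the modules $P_t\boxtimes P'_u$ lexicographically. The map to $\Delta_t\boxtimes^L\Delta'_u$ has fibre in the subcategory generated by the earlier modules, and its target is right orthogonal to them. So it is the required projection, and the corresponding complex is $B_t\otimes_k^LB'_u$. For a polynomial algebra, take the algebra itself. ∎

## 3. Derived Kashiwara operators

### Standard facts

We use the following facts from [KL1, KL2, Ro]. Over any $k$, they follow from the basis theorem for $R_\beta$ and the structure of nilHecke algebras.

The algebra $R_\beta$ is bounded below and free of finite rank in each degree. It has idempotents $e(\nu)$ indexed by the words $\nu$ of weight $\beta$. We write $e(i^a,*)$ and $e(*,i^a)$ for their sums over the words beginning, respectively ending, with $i^a$. A *word of* $X\in D(R_\beta)$ is a word $\nu$ with $e(\nu)X\not\simeq0$.

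Induction $X\circ Y=\operatorname{Ind}(X\boxtimes Y)$ is left adjoint to restriction. Both $\operatorname{Ind}$ and $\operatorname{Res}$ are exact and preserve finitely generated projectives. The *Mackey filtration* of $\operatorname{Res}_{\gamma,\gamma'}(X\circ Y)$ is finite and natural. Its layers are obtained by restricting $X$ to weights $(\beta_1,\beta_2)$ and $Y$ to $(\beta_3,\beta_4)$ with $\beta_1+\beta_3=\gamma$, exchanging the middle factors, inducing, and shifting by $q^{-\beta_2\cdot\beta_3}$. In particular, the words of $X\circ Y$ are shuffles of words of $X$ and of $Y$.

Let $\psi$ be the anti-involution fixing the generators, and define a symmetric pairing
$$(X,Y)=X^\psi\otimes^L_{R_\beta}Y.$$
It satisfies $(X\circ Y,Z)\cong(X\boxtimes Y,\operatorname{Res}Z)$. We write $\operatorname{val}(\mathcal X,\mathcal Y)$ for the infimum of $\operatorname{val}(X,Y)$ over two classes of objects.

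Put $q_i=q^{d_i}$. The divided power projective $\theta_i^{(a)}=q_i^{-a(a-1)/2}k[x_1,\dots,x_a]$ satisfies
$$\theta_i^{(a)}\circ\theta_i^{(c)}\cong{a+c\brack c}_{q_i}\theta_i^{(a+c)},\qquad
\operatorname{Res}\theta_i^{(a+c)}\cong q_i^{-ac}\,\theta_i^{(a)}\boxtimes\theta_i^{(c)},\qquad
(\theta_i^{(a)},\theta_i^{(a)})\cong\mathrm{Sym}_a,$$
where $\mathrm{Sym}_a=k[x_1,\dots,x_a]^{S_a}$. Every induction product $P$ of divided powers is *self-dual*, meaning that $(P,-)\cong\operatorname{RHOM}(P,-)$. Hence $(\mathcal N,\mathcal N^\perp)=0$ when $\mathcal N=\operatorname{Loc}(\mathcal S)$ for a set $\mathcal S$ of such modules.

Reflecting diagrams in a vertical line, with a sign on crossings, is an automorphism of $R_\beta$. It preserves the pairing and the divided powers, and it reverses $\circ$. Every statement below therefore has a *mirror image*. Mirror constructions are marked by $*$.

### The operators

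Put $\mathcal J_i^a=\operatorname{Loc}(R_\beta e(i^a,*))$ and $\mathcal J_i=\mathcal J_i^1$. Thus $(\mathcal J_i^a)^\perp$ consists of the complexes with no word beginning with $i^a$. Write
$$p_iZ\to Z\to\pi_iZ$$
for the triangle associated with $\mathcal J_i$. For $a\ge0$ define
$$\Phi_i^aZ=\theta_i^{(a)}\circ\pi_iZ,\qquad \Psi_i^aZ=(\pi_i^*Z)\circ\theta_i^{(a)}.$$
We drop the index $i$ when it is fixed, and write $\operatorname{Res}_a=\operatorname{Res}_{a\alpha_i,\,\beta-a\alpha_i}$.

Let $Z_{\le a}$ be the projection of $Z$ to $(\mathcal J^{a+1})^\perp$, and let $\operatorname{gr}_aZ$ be the $\mathcal J^a$-part of $Z_{\le a}$. The functors $\operatorname{gr}_a$ are exact, and $Z$ is built from the $\operatorname{gr}_aZ$. Since $\Phi^aW\in\mathcal J^a\cap(\mathcal J^{a+1})^\perp$, the object $\operatorname{gr}_c\Phi^aW$ is $\Phi^aW$ for $c=a$ and is zero otherwise.

**Lemma 3.1.**

1. *$(\Phi^aX,\Phi^bY)$ is zero for $a\ne b$, and is $\mathrm{Sym}_a\otimes(\pi X,\pi Y)$ for $a=b$.*
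2. *The functor $\pi$ preserves perfect complexes. If $\operatorname{Res}_aZ\cong\theta^{(a)}\boxtimes W$, then $\operatorname{gr}_aZ\cong\Phi^aW$.*
3. *For $i\ne j$ we have $\Phi_i^a\Psi_j^bZ\cong\Psi_j^b\Phi_i^aZ$.*

*Proof.* (1) Assume $a\ge b$. By the Mackey filtration, $\operatorname{Res}_a\Phi^bY$ is zero for $a>b$, and is $\theta^{(a)}\boxtimes\pi Y$ for $a=b$.

(2) No word of $Z_{\le a}$ begins with $i^{a+1}$. By the Mackey filtration, the counit
$$\operatorname{Ind}\operatorname{Res}_aZ_{\le a}\to Z_{\le a}$$
therefore becomes an isomorphism after applying $\operatorname{Res}_a$. Its source lies in $\mathcal J^a$. So its source is $\operatorname{gr}_aZ$ and its cone is $Z_{\le a-1}$. Since $Z_{\le a}=Z$ for large $a$ and $Z_{\le0}=\pi Z$, the first assertion follows.

Again by the Mackey filtration, $\operatorname{Res}_a$ maps $\mathcal J^{a+1}$ into $\mathcal J'=\operatorname{Loc}(\theta^{(a)}\boxtimes R_{\beta-a\alpha_i}e(i,*))$. Also $\operatorname{Res}_aZ_{\le a}\in\mathcal J'^\perp$. Hence $\operatorname{Res}_aZ_{\le a}$ is the projection of $\operatorname{Res}_aZ$ to $\mathcal J'^\perp$, which is $\theta^{(a)}\boxtimes\pi W$.

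(3) The functor $-\circ\theta_j^{(b)}$ preserves both $\mathcal J_i$ and $\mathcal J_i^\perp$, so it commutes with $\pi_i$. Likewise $\theta_i^{(a)}\circ-$ commutes with $\pi_j^*$. It remains to commute $\pi_i$ with $\pi_j^*$.

We have just seen that $\pi_i$ preserves $\mathcal J_j^*$. For $Z\in(\mathcal J_j^*)^\perp$ and $W\in\mathcal J_j^*$,
$$(W,\pi_iZ)\cong(\pi_iW,\pi_iZ)\cong(\pi_iW,Z)=0.$$
So $\pi_i$ also preserves $(\mathcal J_j^*)^\perp$, and therefore commutes with $\pi_j^*$. ∎

### Left and right operators of the same colour

Put $\mathcal K_i=\mathcal J_i^\perp\cap(\mathcal J_i^*)^\perp$. It consists of the complexes with no word beginning or ending with $i$. For $X\in\mathcal K_i$ of weight $\gamma$, and for $n\ge0$, put
$$m=-\langle h_i,\gamma\rangle,\qquad r=n-m.$$
For $0\le a\le n$ define
$$M_a=\theta^{(a)}\circ X\circ\theta^{(n-a)},\qquad Y_a=\Phi^a\Psi^{n-a}X,\qquad Y_a^*=\Psi^{n-a}\Phi^aX.$$
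These objects are zero for other values of $a$. We write $Y_a(X)$, and so on, when $X$ varies.

**Lemma 3.2.**

1. *The fibre of $M_a\to Y_a$ is built from the objects $q_i^{c(c-r)}g_{a,c}\,Y_{a+c}$ for $c\ge1$, where $g_{a,c}\in1+q\mathbb N[q]$. The fibre of $M_a\to Y_a^*$ is built from the objects $q_i^{c(c-r)}g_{n-a,c}\,Y^*_{a-c}$ for $c\ge1$.*
2. *The grading shifts of each of the three families generate the same triangulated subcategory $\mathcal T_n(X)$. If $n\ne n'$ and the total weights agree, then $(\mathcal T_n(X),\mathcal T_{n'}(X'))=0$.*
3. *$Y_a=0$ for $a<r$, and $Y_a^*=0$ for $a>m$.*
4. *If $0<r\le c$, then*
$$\operatorname{gr}_{a+c}Y_a^*\equiv q_i^{c(c-r)}Y_{a+c}\mod q\,q_i^{c(c-r)}\langle Y_{a+c}\rangle.$$

*Proof.* Put $b=n-a$.

(1) For $c\le b$ a single Mackey layer survives, and it gives
$$\operatorname{Res}_c(X\circ\theta^{(b)})\cong q_i^{cm-c(b-c)}\,\theta^{(c)}\boxtimes(X\circ\theta^{(b-c)}).$$
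For $c>b$ the restriction vanishes. By Lemma 3.1(2),
$$\operatorname{gr}_c(X\circ\theta^{(b)})\cong q_i^{c(m-b+c)}\Phi^c(X\circ\theta^{(b-c)}).$$
Now apply $\theta^{(a)}\circ-$. The resulting binomial coefficient lies in $q_i^{-ac}(1+q\mathbb N[q])$, and $c(m-b+c)-ac=c(c-r)$. The second assertion is the mirror image of the first.

(2) The first assertion follows from (1) by triangularity. For the second, suppose $n>n'$. Then $X'$ has nonzero weight, and its words begin and end with letters other than $i$. So no word of $M_{a'}(X')$ both begins with $i^a$ and ends with $i^{n-a}$. By adjunction, $(M_a(X),M_{a'}(X'))=0$.

(3) Suppose $b>m$. We show that $W=\pi(X\circ\theta^{(b)})$ is zero. Its weight $\delta$ satisfies $\langle h_i,\delta\rangle=2b-m>b$. No word of $W$ begins with $i$. Since $W\in\mathcal T_b(X)$, no word of $W$ ends with $i^{b+1}$. So the homology of $W$ is a module over
$$S=R_\delta/\big(e(i,*),\,e(*,i^{b+1})\big).$$
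It suffices to show that $S=0$. The graded pieces of $S$ are finitely generated over $k$, so we may assume that $k$ is a field.

Over a field, $\bigoplus_\delta K_0(R_\delta\text{-gproj})\cong\mathbf f_{\mathcal A}$ as algebras [KL1, KL2, Ro]. Thus $P\mapsto\dim_q(P,S)$ extends to a linear map $\mathbf f_\delta\to\mathbb Q((q))$. This map vanishes on $\theta_i\mathbf f+\mathbf f\theta_i^{b+1}$, and it suffices to show that this sum contains $\mathbf f_\delta$.

After reversing products, we need $\mathbf f_\delta\subset\mathbf f\theta_i+\theta_i^{b+1}\mathbf f$. Choose $\Lambda$ with $\langle h_i,\Lambda\rangle=0$ and $\langle h_j,\Lambda\rangle\gg0$ for $j\ne i$. Then $(\mathbf f/\mathbf f\theta_i)_\delta$ is the $(\Lambda-\delta)$-weight space of an integrable module [Lu, 3.5.6]. Its $h_i$-weight is at most $-(b+1)$, so it lies in the image of $F_i^{b+1}$.

This proves the first assertion, and the second is its mirror image.

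(4) By (1), the congruence holds with $M_a$ in place of $Y_a^*$. Apply $\operatorname{gr}_{a+c}$ to the fibre of $M_a\to Y_a^*$. By (1) and induction on $a$, the result is built from objects of $q_i^e\langle Y_{a+c}\rangle$, where $c'\ge1$ and
$$e=c'(c'-r)+(c+c')(c+c'-r)=c(c-r)+2c'(c'+c-r)>c(c-r).\qquad∎$$

## 4. A Gram–Schmidt lemma

**Lemma 4.1.** *Let $P_1,\dots,P_N\in R_\beta\text{-gproj}$ be self-dual, and define $D_t$ and $\Delta_t$ as in Section 2. Suppose we are given morphisms $P_t\to U_t$ with cones in $D_{t-1}$. Assume that $\operatorname{val}(U_t,U_u)\ge0$ for all $t,u$, with strict inequality for $t\ne u$. Put $\mathcal L_t=\langle U_1,\dots,U_t\rangle$. Then:*

1. *$\Delta_t\equiv U_t\bmod q\mathcal L_{t-1}$.*
2. *If $\operatorname{val}(U_u,Z)\ge0$ for all $u\le t$, then the $D_t$-part of $Z$ lies in $\mathcal L_t$.*

*Proof.* We use induction on $t$. The object $\Delta_t$ is also the projection of $U_t$ to $D_{t-1}^\perp$. So (1) follows by applying (2) for $t-1$ to $q^{-1}U_t$. In particular $\Delta_t\in\mathcal L_t$, and hence $\operatorname{val}(\Delta_t,\Delta_t)\ge0$.

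For (2), let $W$ be the cone of the map from the $D_{t-1}$-part of $Z$ to its $D_t$-part. By induction, it suffices to show that $W\in\langle\Delta_t\rangle$.

The object $W$ lies in $\mathcal C=D_t\cap D_{t-1}^\perp$. On $\mathcal C$ we have
$$\operatorname{RHOM}(\Delta_t,-)\cong\operatorname{RHOM}(P_t,-)\cong(P_t,-)\cong(\Delta_t,-).\tag{4.1}$$
In particular, the $q^d\Delta_t$ are compact generators of $\mathcal C$. By orthogonality, $(\Delta_t,W)\cong(\Delta_t,Z)$, which has valuation $\ge0$.

Form the triangle $W'\to W\to W''$ in $\mathcal C$ with $W'\in\langle\Delta_t\rangle$ and $W''\in\langle\Delta_t\rangle^\perp$. By construction, $\operatorname{RHOM}(\Delta_t,W'')$ vanishes in degrees $\ge0$. It also vanishes in negative degrees, since this is true for $W'$ and for $W$. Thus $W''=0$. ∎

We apply the lemma to the following objects. Fix a sequence $(i_1,i_2,\dots)$ in which every element of $I$ occurs infinitely often. A *string* is a finitely supported sequence $s=(a_1,a_2,\dots)$ of nonnegative integers. It spells the word $i_1^{a_1}i_2^{a_2}\cdots$. Put
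$$P_s=\theta_{i_1}^{(a_1)}\circ\theta_{i_2}^{(a_2)}\circ\cdots,\qquad U_s=\Phi_{i_1}^{a_1}\Phi_{i_2}^{a_2}\cdots k.$$

For each word of weight $\beta$, take the lexicographically largest string spelling it. This gives a finite set $\Sigma_\beta$, which we list in decreasing lexicographic order. If $s\in\Sigma_\beta$ and $s'$ spells the same word, then $P_{s'}$ is a sum of shifts of $P_s$. Hence the $P_s$ with $s\in\Sigma_\beta$ generate $D(R_\beta)$. Those with $a_1\ge1$ form an initial segment of the list and generate $\mathcal J_{i_1}$.

The maps $Z\to\pi_jZ$ give a morphism $P_s\to U_s$. Its fibre is built from objects
$$\theta_{i_1}^{(a_1)}\circ\cdots\circ\theta_{i_p}^{(a_p)}\circ Z\qquad\text{with }Z\in\mathcal J_{i_p}.$$
Such an object lies in the subcategory generated by the $P_{s'}$ with $s'$ beginning $(a_1,\dots,a_{p-1},a_p+1)$. So the fibre lies in $\operatorname{Loc}(P_{s'}:s'\in\Sigma_\beta,\ s'>s)$. Thus all hypotheses of Lemma 4.1 hold, apart from the estimates on the pairing. We prove those next.

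## 5. The crystal lattice

Define finite sets of objects by $\mathfrak M_0=\{k\}$ and
$$\mathfrak M_\beta=\{\Phi_i^aU,\ \Psi_i^aU:\ i\in I,\ a\ge1,\ U\in\mathfrak M_{\beta-a\alpha_i}\}.$$
These objects are perfect by Lemma 3.1(2). Put
$$L_\beta=\langle\mathfrak M_\beta\rangle,\qquad L_{\beta,i}=\langle\Phi_i^aU:\ a\ge1,\ U\in\mathfrak M_{\beta-a\alpha_i}\rangle.$$

From now on, $\equiv$ without a modulus means congruence modulo $qL_\beta$. A *crystal object* is an object congruent to $0$ or to a member of $\mathfrak M_\beta$. Crystal objects lie in $L_\beta$. For $a\ge1$, the functor $\Phi_i^a$ maps $L_{\beta-a\alpha_i}$ into $L_{\beta,i}$. It therefore takes congruences to congruences modulo $qL_{\beta,i}$, and it preserves crystal objects.

**Theorem 5.1.** *The following statements and their mirror images hold in every weight $\beta$.*

* **(C1)** $\operatorname{val}(L_\beta,L_\beta)\ge0$.
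* **(C2)** *For each $i$, the functor $\pi_i$ preserves $L_\beta$, and every crystal object is congruent to some $\Phi_i^a\Psi_i^bX$, where $a,b\ge0$ and $X$ is a crystal object in $\mathcal K_i$.*
* **(C3)** *If $\beta\ne0$, every crystal object is congruent to $\Phi_j^aW$ for some $j$, some $a\ge1$ and some crystal object $W$.*

Before the proof we record two consequences. In a weight where (C2) holds, every crystal object $U$ satisfies
$$\pi_iU\equiv U\quad\text{or}\quad\pi_iU\equiv0,\tag{5.1}$$
according as $a=0$ or $a\ge1$. So $\Phi_i^0=\pi_i$ also preserves congruences and crystal objects in that weight.

**Lemma 5.2.** *Assume (C1) and (C2) in all weights of height less than that of $\beta$. Let $s,s'$ be strings of weight $\beta$ with nonzero first entries. Then $\operatorname{val}(U_s,U_{s'})\ge0$. The complex $(U_s,U_{s'})_0$ is zero if $s\ne s'$, and is $k$ or zero if $s=s'$. If (C1) and (C2) also hold in weight $\beta$, the same is true for all strings of weight $\beta$.*

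*Proof.* Write $U_s=\Phi_{i_1}^{a_1}U$ and $U_{s'}=\Phi_{i_1}^{a_1'}U'$, where $U$ and $U'$ are the crystal objects attached to the tails of the strings. By Lemma 3.1(1), the pairing vanishes unless $a_1=a_1'$. In that case it equals $\mathrm{Sym}_{a_1}\otimes(\pi_{i_1}U,\pi_{i_1}U')$. By (C1) and (5.1), this has valuation $\ge0$, and its degree zero part is zero or $(U,U')_0$. Repeat the argument with the tails. It ends at $(k,k)=k$. ∎

*Proof of Theorem 5.1.* The case $\beta=0$ is clear. Let $\beta\ne0$, and assume the theorem in all smaller heights. Write $L=L_\beta$ and $L_i=L_{\beta,i}$.

**Step 1: the part generated by one colour.** Lemma 3.1(1) and induction give
$$\operatorname{val}(L_i,L_i)\ge0.\tag{5.2}$$
Let $a\ge1$, and let $U$ be a crystal object of weight $\beta-a\alpha_i$. Apply (C2) to $U$. Since $\Phi_i^a\Phi_i^{a'}$ is $\Phi_i^a$ for $a'=0$ and is zero for $a'\ge1$, we obtain
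$$\Phi_i^aU\equiv\Phi_i^a\Psi_i^bX\mod qL_i\tag{5.3}$$
for some $b\ge0$ and some crystal object $X\in\mathcal K_i$, possibly zero. Call the objects on the right of (5.3) *test objects*. They lie in $L_i$.

Take $i_1=i$. By Lemma 5.2, Lemma 4.1 applies to the strings in $\Sigma_\beta$ with $a_1\ge1$. For every integer $N$ it gives:
$$\text{if }\operatorname{val}(\Phi_i^aU,Z)\ge N\text{ for all }a\ge1\text{ and all crystal objects }U,\text{ then }p_iZ\in q^NL_i.\tag{5.4}$$

**Step 2: exchanging operators of the same colour.** Let $n\ge1$, and let $X\in\mathcal K_i$ be a crystal object of weight $\beta-n\alpha_i$. In the notation of Lemma 3.2, we claim that
$$\begin{aligned}
Y_a^*&\equiv Y_a\mod qL&&\text{if }r\le0,\\
Y_a^*&\equiv Y_{a+r}\mod qL_i&&\text{if }r>0\text{ and }0\le a\le m.
\end{aligned}\tag{5.5}$$
By Lemma 3.2(3), this accounts for all nonzero members of both families.

Note that $Y_c\in L_i$ for $c\ge1$, and $Y_c^*\in L$ for $c<n$. If $r\le0$, all the exponents $c(c-r)$ in Lemma 3.2(1) are positive. Hence $Y_a\equiv M_a\equiv Y_a^*$.

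Now let $r>0$. We use induction on $a$, for all $X$ simultaneously. Put $Z=Y_a^*$, and form the triangle $Z'\to Z\to Z''$ associated with $\mathcal J^{a+r}$. By Lemma 3.2(4),
$$Z'\equiv Y_{a+r}\mod qL_i.$$
In particular $Z'\in L_i$. It remains to prove that $Z''\in qL_i$.

By Lemma 3.2(2) and (3), $Z''$ is built from homological and grading shifts of the $Y_c$ with $r\le c<a+r$. So $Z''=p_iZ''$, and $Z''\in q^NL_i$ for some $N$. Suppose $N\le0$. Then $Z\in q^NL_i$ as well. We show that $Z''\in q^{N+1}L_i$, which suffices by iteration.

By (5.2)–(5.4), it is enough to show that $\operatorname{val}(G,Z'')\ge N+1$ for each test object $G=\Phi^c\Psi^bX'$. By Lemmas 3.1(1) and 3.2(2), the pairing $(G,Z'')$ vanishes unless $b+c=n$ and $r\le c<a+r$. In that case $G\in(\mathcal J^{a+r})^\perp$, so
$$(G,Z'')\cong(G,Z).$$
Since $c-r<a$, induction gives
$$G=Y_c(X')\equiv Y^*_{c-r}(X')\mod qL_i.$$
The mirror image of Lemma 3.1(1) gives $(Y^*_{c-r}(X'),Z)=0$. Finally, $\operatorname{val}(qL_i,Z)\ge N+1$ by (5.2). Hence $\operatorname{val}(G,Z)\ge N+1$, and (5.5) is proved.

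**Step 3: proof of (C3).** Let $U=\Phi_i^aU'$, where $a\ge1$ and $U'$ is a crystal object. We claim:

> $(\dagger)$ For every $j$ there are $b\ge0$ and a crystal object $W$ with $U\equiv\Psi_j^bW$. For at least one $j$ we can take $b\ge1$.

If $j\ne i$, the mirror image of (C2) gives $U'\equiv\Psi_j^bW'$ with $W'$ a crystal object. Then $U\equiv\Psi_j^b\Phi_i^aW'$ by Lemma 3.1(3). If $j=i$, combine (5.3) with (5.5). This proves the first assertion.

For the second, we may assume $U\not\equiv0$. The argument for $j=i$ gives $b\ge1$ unless $r\le0$ and $U\equiv Y_n=\Phi_i^nX$. In that case $m\ge n\ge1$, so $X$ has nonzero weight. The mirror image of (C3) then gives $X\equiv\Psi_j^cW'$ with $c\ge1$. If $j=i$, then $X=\pi_i^*X\equiv0$, contrary to our assumption. So $j\ne i$, and $U\equiv\Psi_j^c\Phi_i^nW'$. This proves $(\dagger)$.

The claim and its mirror image give (C3) and its mirror image. It follows that $(\dagger)$ and its mirror image hold for every crystal object of weight $\beta$.

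**Step 4: proof of (C1).** Let $N$ be the minimum of $\operatorname{val}(U,U')$ over $U,U'\in\mathfrak M_\beta$. These are finitely many perfect complexes, so $N>-\infty$. Moreover $\operatorname{val}(L,L)\ge N$.

Suppose $N<0$, and choose $U,U'$ attaining the minimum. By Step 3, we have $U'\equiv\Psi_j^cW'$ for some $j$ and some $c\ge1$, and $U\equiv\Psi_j^bW$ for the same $j$. Since $\operatorname{val}(qL,L)>N$,
$$(U,U')_N\simeq(\Psi_j^bW,\Psi_j^cW')_N.$$
By the mirror image of Lemma 3.1(1), the right side vanishes if $b\ne c$. If $b=c$, it vanishes by that lemma and induction. This is a contradiction.

**Step 5: proof of (C2).** By (C1) and (5.4), $p_i$ preserves $L$. Hence so does $\pi_i$, and likewise $p_i^*$ and $\pi_i^*$.

Let $U$ be a crystal object. By Step 3, $U\equiv\Phi_i^aW\equiv\Psi_i^bW'$ for crystal objects $W,W'$. If $a\ge1$, apply (5.3). If $b\ge1$, apply the mirror image of (5.3), followed by (5.5).

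If $a=b=0$, then $p_iU$ and $p_i^*U$ lie in $qL$. The same holds for every object congruent to $U$. So every map in the sequence
$$U\to\pi_iU\to\pi_i^*\pi_iU\to\pi_i\pi_i^*\pi_iU\to\cdots$$
has its cone in $qL$. The homotopy colimit $X$ is therefore congruent to $U$. The sequence has cofinal subsequences in $\mathcal J_i^\perp$ and in $(\mathcal J_i^*)^\perp$, so $X\in\mathcal K_i$. Thus $U\equiv\Phi_i^0\Psi_i^0X$, and the induction is complete. ∎

**Theorem 5.3.** *Some subsequence of $(P_s)_{s\in\Sigma_\beta}$ is a positive system for $R_\beta$.*

*Proof.* By Theorem 5.1 and Lemma 5.2, Lemma 4.1 applies to all of $\Sigma_\beta$. By (4.1) and Lemma 4.1(1), the complex $B_s\cong(\Delta_s,\Delta_s)$ has valuation $\ge0$. Its degree zero part is $(U_s,U_s)_0$, which is $k$ or zero. If it is zero, then the identity of $\Delta_s$ is zero. In that case $P_s$ lies in the subcategory generated by its predecessors, and we discard it. ∎

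## 6. The 2-category and the cyclotomic quotients

### The basis theorem

Let $k_0$ be the ring obtained from $\mathbb Z$ by adjoining the coefficients of the $Q_{ij}$ as indeterminates and inverting the leading ones. All our categories are obtained from their versions over $k_0$ by base change. Let $F$ be an algebraic closure of the fraction field of $k_0$.

Take two words in the $\mathcal E_i$ and $\mathcal F_i$. For each matching of their endpoints compatible with labels and orientations, choose a diagram in which no strand crosses itself and no two strands cross twice. Put any number of dots at one chosen point of each strand. On the right, put a monomial in the algebra $\Pi$ of bubbles, which is a polynomial algebra on generators of positive degree. The *basis theorem* says that these diagrams form a basis of the 2-morphisms of all degrees between the two words.

They span by the diagram reduction of [KL3, Proposition 3.11]. That reduction inverts only the leading coefficients of the $Q_{ij}$, so it is valid over $k_0$; see [CL, Br1] for the relations with general parameters. They are linearly independent over $F$ by Webster's non-degeneracy theorem [We2, Theorem A]; see also [BWW, §5.2]. Hence they form a basis over $k_0$, and therefore over every $k$.

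The same theorem, together with [KL3], gives the algebra isomorphism
$$K_0(\operatorname{Kar}\mathcal U_F)\cong\dot{\mathbf U}_{\mathcal A}.\tag{6.1}$$

### A positive system for $\mathcal U(\lambda,\mu)$

Call a word *ordered* if all its $\mathcal E$'s are to the left of all its $\mathcal F$'s. By the commutation isomorphisms, every 1-morphism is a summand of a sum of shifts of ordered words.

Let $A$ be the graded algebra of all 2-morphisms between ordered words from $\lambda$ to $\mu$. Here $xy$ means $x$ followed by $y$. Then $\operatorname{Kar}\mathcal U(\lambda,\mu)\simeq A\text{-gproj}$.

**Proposition 6.1.** *The algebra $A$ has a positive system.*

*Proof.* Let $e_\ell$ be the sum of the identities of the ordered words of length $\ell$. The basis diagrams between these words in which every strand joins bottom to top span a subalgebra
$$H_\ell\cong\prod R_\alpha\otimes R_{\alpha'}\otimes\Pi.$$
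The product is finite, over the pairs with $\alpha-\alpha'=\mu-\lambda$ and $\operatorname{ht}(\alpha+\alpha')=\ell$. By Theorem 5.3 and Lemma 2.2, $H_\ell$ has a finite positive system $(P_{\ell,t})_t$. Let $\Delta_{\ell,t}$ be its projections.

We can choose the basis of $A$ to consist of the composable products $xhy$ of the following form. The factor $h$ is a basis element of some $H_\ell$. The factor $x$ consists of dotted caps and of undotted through strands that do not cross one another. The factor $y$ is of the same kind, with cups. Call $\ell$ the *width* of $xhy$.

Let $J_\ell$ be the ideal generated by $e_0,\dots,e_\ell$. We claim that it is spanned by the basis elements of width at most $\ell$. It clearly contains them. Conversely, modulo $J_{\ell-1}$, the module $Ae_\ell$ is spanned by the products $xh$ of width $\ell$, and $e_\ell A$ by the products $hy$ of width $\ell$. Since $H_\ell$ is a subalgebra, the claim follows by induction.

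Consequently, the $(A,H_\ell)$-bimodule $S_\ell=Ae_\ell/J_{\ell-1}e_\ell$ has three properties:

* It equals $\bigoplus_xxH_\ell$, so it is projective as a right $H_\ell$-module.
* We have $e_\ell S_\ell=H_\ell$, and $e_{\ell'}S_\ell=0$ for $\ell'<\ell$.
* As a left $A$-module, $J_\ell/J_{\ell-1}=\bigoplus_yS_\ell y$ is a sum of shifts of summands of $S_\ell$.

The last property shows, by induction, that $S_\ell$ and $J_\ell$ lie in $\operatorname{Loc}(Ae_0,\dots,Ae_\ell)$.

Order the modules $\widetilde P_{\ell,t}=Ae_\ell\otimes_{H_\ell}P_{\ell,t}$ lexicographically. For fixed $\ell$ they generate $\operatorname{Loc}(Ae_\ell)$, so together they generate $D(A)$. Consider the maps
$$\widetilde P_{\ell,t}\to S_\ell\otimes_{H_\ell}P_{\ell,t}\to S_\ell\otimes_{H_\ell}\Delta_{\ell,t}.$$
By the preceding paragraph, both have fibre in the subcategory generated by the predecessors of $\widetilde P_{\ell,t}$. By the second property, the last term is right orthogonal to those predecessors. So it is the required projection. The same property gives
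$$\operatorname{RHOM}_A(\widetilde P_{\ell,t},\,S_\ell\otimes_{H_\ell}\Delta_{\ell,t})\cong\operatorname{RHOM}_{H_\ell}(P_{\ell,t},\Delta_{\ell,t}).\qquad∎$$

### Cyclotomic quotients

The algebra $R^\Lambda_\beta$ is a finitely generated projective $k$-module [KK, §4]. In particular, its dots are nilpotent. The next proof uses Webster's framing [We1] and a form of the Kang–Kashiwara exact sequence [KK].

**Proposition 6.2.** *The algebra $R_\beta^\Lambda$ has a positive system.*

*Proof.* Put $\Lambda_i=\langle h_i,\Lambda\rangle$. Add a vertex $\infty$ with
$$d_\infty=1,\qquad\alpha_\infty\cdot\alpha_i=-d_i\Lambda_i,\qquad Q_{i\infty}(x,z)=(x-z^{d_i})^{\Lambda_i}.$$
The dot $z$ on the unique $\infty$-strand is central in $R_{\beta+\alpha_\infty}$, and this algebra is free over $k[z]$. Put $T=R_{\beta+\alpha_\infty}/(z)$. Applying $T\otimes^L-$ to the system of Theorem 5.3 replaces $B_t$ by the cone of $z\colon q^2B_t\to B_t$. So it gives a positive system $(P_t)$ for $T$.

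Choose $(i_1,i_2,\dots)$ to begin with all the elements of $I$. Then an initial segment of this system generates $\mathcal J=\operatorname{Loc}(Te(j,*):j\in I)$.

Let $J$ be the ideal generated by the idempotents $e(j,*)$ with $j\in I$, and put $e=e(\infty,*)$. By the KLR basis theorem, $eTe=R_\beta$, and $eJe$ is generated by the double crossings of the $\infty$-strand with its neighbour. These are the elements $x_1^{\Lambda_{\nu_1}}e(\nu)$. Thus $T/J=R^\Lambda_\beta$.

We claim that the projection of each $Te(\nu)$ to $\mathcal J^\perp$ is concentrated in homological degree zero. By its universal property, it is then $(T/J)e(\nu)$. We argue by induction on the length of $\nu$. The claim is clear if $\nu=(\infty)$ or if $\nu$ does not begin with $\infty$.

Otherwise write $\nu=\nu'i$ with $i\in I$, and let $M$ be the projection of the projective module attached to $\nu'$. Since $-\circ\theta_i$ preserves $\mathcal J$, we need the projection of $M\circ\theta_i$. The Mackey filtration and adjunction give a map
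$$f\colon q^c\,\theta_i\circ M\to M\circ\theta_i,$$
for some $c$, which is bijective after multiplication by any $e(j,*)$ with $j\in I$. So its kernel and cokernel are $R^\Lambda_\beta$-modules.

Consider the sum of the $N$th powers of the dots on the $i$-strands. This element is central, and for large $N$ it kills both $M$ and $\ker f$. It therefore acts on $\theta_i\circ M$ as $\operatorname{Ind}(x^N\boxtimes1)$, which is injective. Hence $\ker f=0$. Since the source of $f$ lies in $\mathcal J$, the desired projection is $\operatorname{coker}f$. This proves the claim.

It follows that $J\in\mathcal J$, so $(T/J)\otimes_T^L-$ is the projection to $\mathcal J^\perp$. This functor kills the initial segment of our system and fixes the remaining $\Delta_t$. The remaining modules $(T/J)\otimes_TP_t$ therefore form a positive system. ∎

## 7. Proofs of the main results

**Theorem B.** Choose the positive systems over $k_0$. By Lemma 2.2, they remain positive systems over $F$ and over $k$.

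The ring $k_0$ is obtained from $\mathbb Z$ by adjoining polynomial and Laurent variables, so $K_0(k_0)=\mathbb Z$. Proposition 2.1 for $K$-theory shows that the classes $[q^dP_t]$ form a $\mathbb Z$-basis of the Grothendieck group, both over $k_0$ and over $F$. So base change from $k_0$ to $F$ is an isomorphism on Grothendieck groups.

Over $F$, these groups are the three integral forms in the statement, by (6.1), by [KL1, KL2, Ro] and by [KK], respectively. Thus the classes $[q^dP_t]$ form $\mathbb Z$-bases of the integral forms. Proposition 2.1 over $k$ now proves the theorem. ∎

**Theorem A.** We have $HH_0(k)=k$ and $HH_n(k)=0$ for $n>0$. So Theorem B gives the vanishing statement. For $n=0$, its isomorphism is the $k$-linear extension of
$$\dot{\mathbf U}_{\mathcal A}\cong K_0(\operatorname{Kar}\mathcal U_{k_0})\longrightarrow K_0(\operatorname{Kar}\mathcal U_k)\xrightarrow{\,[P]\mapsto[\mathrm{id}_P]\,}\operatorname{Tr}(\mathcal U_k).$$
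Each of these maps respects horizontal composition and the grading shift. Hence the isomorphism is one of $k[q,q^{-1}]$-algebras. ∎

**Corollary C.** Let $A$ be $R_\beta$, $R^\Lambda_\beta$ or the algebra of Proposition 6.1. Let $C$ be the Hochschild–Mitchell complex of the category with objects $q^dAe$, where $e$ runs over the word idempotents. It is a complex of projective $k[q,q^{-1}]$-modules, and $C/(q-1)C$ computes $HH_*(A)_0$.

By Proposition 2.1, $H_*(C)$ is concentrated in homological degree zero and is free over $k[q,q^{-1}]$ on the classes $[\mathrm{id}_{P_t}]$. This proves the assertion in internal degree zero.

By Lemma 2.2, the same argument applies to $A\otimes k[y]$ with $\deg y=1$. It shows that $HH_*(A)_0\to HH_*(A\otimes k[y])_0$ is an isomorphism. On the other hand, the Künneth formula gives
$$HH_*(A\otimes k[y])_0=\bigoplus_{d\ge0}HH_*(A)_{-d}\otimes HH_*(k[y])_d.$$
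Every $HH_*(k[y])_d$ is a nonzero free $k$-module. Hence $HH_*(A)_{-d}=0$ for $d>0$. ∎
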